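\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{eg}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\newcommand{\an}{\mathrm{an}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\uv}{\underline{v}}

\title{Topological rigidity of Berkovich spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study homeomorphisms between the Berkovich analytifications of normal projective varieties of dimension at least two. We prove that every such homeomorphism is induced by an isomorphism of schemes, when the ground fields are complete, algebraically closed, of residue characteristic zero, and have no countable dense subset. In particular, the topological space $X^\an$ alone determines both $X$ and the valued ground field.
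\end{abstract}
\maketitle

\section{Introduction}
In \cite{Ber90}, Berkovich attached to a variety $X$ over a complete non-Archimedean field a locally compact, locally connected space $X^\an$. Later, Hrushovski and Loeser \cite{HL} constructed its model-theoretic counterpart, the stable completion $\widehat X$, and showed that both spaces behave in many respects like sets definable in an o-minimal structure. This analogy has become a working tool in the model theory of algebraically closed valued fields. For instance, Ye \cite{Ye} uses the resulting bound on the number of connected components in families to carry the $\mu$-stabilizers of Peterzil and Starchenko \cite{PS} over to groups definable in such fields. The basic tameness result is the following.

\begin{fact}[{\cite[Chapter 14]{HL}}]\label{fact:HL}
The analytification of a quasi-projective variety admits a strong deformation retraction onto a finite simplicial complex. In an algebraic family of quasi-projective varieties, the analytifications of the fibers have finitely many homotopy types.
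\end{fact}

The real theorem behind this analogy is stronger: a semialgebraic family has finitely many \emph{homeomorphism} types \cite{Hardt}. What is known about homeomorphism types of Berkovich spaces points in the same direction. Hrushovski, Loeser and Poonen \cite{HLP} showed that the analytification of a smooth projective curve over $\mathbb C_p$ is determined up to homeomorphism by a finite graph. De Felipe \cite{dF} obtained results of a similar kind for non-Archimedean links of singularities.

This leaves the question of how much the space $X^\an$ remembers in higher dimension. We show that, over a large class of fields, it remembers everything. We first fix the terminology. A field is \textbf{admissible} if it is algebraically closed, is complete for a nontrivial non-Archimedean absolute value of residue characteristic $0$, and has no countable dense subset. Examples are the completed field of Puiseux series over $\mathbb C$, the Novikov field, and the Hahn field $\mathbb C((t^{\mathbb R}))$.

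Let $X$ and $Y$ be irreducible projective varieties over admissible fields $k$ and $k'$. An isomorphism of schemes $F:X\to Y$ induces on global functions a field isomorphism $\sigma:k'\to k$. We call $F$ \textbf{continuous} if there is $\lambda>0$ with $|\sigma(c)|=|c|^\lambda$ for all $c\in k'$. In that case the formula $|f(F^\an(p))|=|(F^*f)(p)|^{1/\lambda}$ defines a homeomorphism $F^\an:X^\an\to Y^\an$.

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be normal irreducible projective varieties of dimension at least $2$ over admissible fields $k$ and $k'$. Then every homeomorphism $X^\an\to Y^\an$ is equal to $F^\an$ for a unique continuous isomorphism of schemes $F:X\to Y$.
\end{thm}

\begin{rmk}
The homeomorphism is not assumed to respect classical points, analytic domains, skeleta or any other structure. It follows that Fact~\ref{fact:HL} has no analogue for homeomorphism types (Example~\ref{ex:hardt}), and that homeomorphisms of stable completions are automatically algebraic (Section~\ref{sec:stable}). The theorem is false for curves. Our method does not apply to $\mathbb C_p$; see Question~\ref{question}.
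\end{rmk}

The closest earlier result that we know is the theorem of Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} that the \emph{Zariski} topology determines a variety (Fact~\ref{fact:KLOS}). We use it as the last step. The new content of this paper is that the Berkovich topology determines the Zariski topology (Theorem~\ref{thm:zariski}). The contrast between curves and higher dimension parallels the contrast between trees and Euclidean buildings of higher rank in the work of Kleiner and Leeb \cite{KL}, although the proofs are unrelated.

The main observation is that, over an admissible field, every continuous real function is constant on some polydisc. This turns the minimum modulus principle into a purely topological statement, which is therefore inherited by the image of a hypersurface under a homeomorphism. We then show that such an image is algebraic. Several ideas here are borrowed. Descent to countable subfields is a standard device for Berkovich spaces, see \cite{Poi}. Proposition~\ref{prop:min} is modeled on the continuity principle of Hartogs. Proposition~\ref{prop:siegel} combines a Bernstein--Walsh inequality with Siegel's counting argument, as in Andreotti's theory of pseudoconcave spaces \cite{And}.

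Section~\ref{sec:facts} lists the facts about analytifications that we need. Section~\ref{sec:generic} constructs generic polydiscs, and Section~\ref{sec:min} proves the minimum principle. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:examples} contains examples.

\section{Berkovich spaces over admissible fields}
\subsection{Topology of analytifications}\label{sec:facts}
A variety is a reduced separated scheme of finite type over a field. We write $\bA^n$ and $\bP^n$ for the analytifications of $\mathbb A^n$ and $\mathbb P^n$, and $\cH(p)$ for the completed residue field of a point $p$. For $W\subseteq\bA^n$, we write $W\times\bA^1$ for the preimage of $W$ in $\bA^{n+1}$. When $k$ is algebraically closed, the points of $V(k)\subseteq V^\an$ are called \textbf{classical}.

Polydiscs are open, with classical center and radii in $|k^\times|$. For $\theta\in|k^\times|$ with $\theta<1$, we denote by $\theta W$ the polydisc with the same center as $W$ and radii multiplied by $\theta$. Recall that an invertible analytic function on a polydisc has constant absolute value.

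\begin{fact}[{\cite[Chapters 2 and 3]{Ber90}, \cite[Chapter 9]{Duc}}]\label{fact:basic}
Let $V$ be a variety over a complete nontrivially valued field $k$.
\begin{enumerate}
\item The space $V^\an$ is Hausdorff, locally compact and locally connected. It is connected if and only if $V$ is connected, and compact if and only if $V$ is proper.
\item If $k$ is algebraically closed, the classical points are dense in $V^\an$, and each smooth classical point has a neighborhood isomorphic to a polydisc.
\item If $Z\subseteq V$ is Zariski closed and nowhere dense, then $Z^\an$ is nowhere dense in $V^\an$. If moreover $V$ is normal and $O\subseteq V^\an$ is open and connected, then $O\setminus Z^\an$ is connected.
\item A flat morphism of varieties induces an open map of analytifications. So does a finite morphism between normal varieties of the same pure dimension.
\end{enumerate}
\end{fact}

\begin{rmk}\label{rmk:comeager}
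Let $k$ be complete, nontrivially valued and algebraically closed. A point of $\bA^n$ is classical if and only if it lies in polydiscs of arbitrarily small radius. Hence the classical points form a comeager subset of $V^\an$ for every variety $V$ over $k$.
\end{rmk}

\begin{fact}[{\cite[Sections 1.4 and 4.2]{Ber90}}]\label{fact:line}
Let $k$ be complete and algebraically closed. For $b\in k$ and $\rho>0$, the closed disc $B(b,\rho)=\{|T-b|\le\rho\}$ and the open disc $\{|T-b|<\rho\}$ have the same unique boundary point $\eta(b,\rho)$ in $\bA^1$. A connected subset of $\bA^1$ with more than one point contains some $\eta(b,\rho)$.

A point that is neither classical nor of the form $\eta(b,\rho)$ is said to be of \textbf{type 4}. These points are exactly the intersections of the decreasing sequences of closed discs with no common classical point. The radii in such a sequence have a positive limit. If $\tau$ is of type 4, then $\cH(\tau)$ has the same value group and residue field as $k$.
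\end{fact}

\begin{fact}[{\cite[Section 6.3]{Ber93}}]\label{fact:split}
Over an admissible field, every finite \'etale cover of an open disc is trivial.
\end{fact}

\subsection{Generic polydiscs}\label{sec:generic}
\textbf{For the rest of this section, $k$ is an admissible field.}

\begin{Def}
Let $k_0\subseteq k$ be a countable subfield. A polydisc $W\subseteq\bA^n$ is \textbf{generic} over $k_0$ if no nonzero polynomial in $k_0[x_1,\dots,x_n]$ has a zero in $W$.
\end{Def}

On such a polydisc, $|P|$ is constant for every $P\in k_0[x]$. In model-theoretic terms, all points of $W$ have the same type over $k_0$.

\begin{lem}\label{lem:taylor}
Let $W$ be generic over $k_0$, with center $a$, and let $k_1$ be the closure in $k$ of the algebraic closure of $k_0(a)$. There is a $k_0$-algebra homomorphism $k_1\to\cO(W)$, $b\mapsto g_b$, such that $g_{a_i}=x_i$, $g_b(a)=b$, and $|g_b|=|b|$ on $W$. Moreover, $|g_b-b|\le\theta|b|$ on $\theta W$.
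\end{lem}
\begin{proof}
The domain $\cO(W)$ contains $k_0(x)$. Its elements that are algebraic over $k_0(x)$ form a field $\mathcal A$, and evaluation at $a$ embeds $\mathcal A$ in the algebraic closure of $k_0(a)$. We claim that this embedding is onto.

Let $b$ be algebraic over $k_0(a)\cong k_0(x)$, and let $Q$ be its minimal polynomial, viewed over $k_0(x)$. The coefficients of $Q$ have constant absolute value on $W$, and its discriminant has no zero there. Let $g$ be the power series root of $Q$ at $a$ with $g(a)=b$. Choose affine coordinates in which $W$ is the unit polydisc centered at $0$, and write $g=\sum_j g^{(j)}$ with $g^{(j)}$ homogeneous of degree $j$. For $u\in k^n$ with all $|u_i|\le1$, Fact~\ref{fact:split} shows that $g(tu)$ converges for $|t|<1$. As a root of $Q$, it is bounded by a constant $C$ independent of $u$. Hence $|g^{(j)}(u)|\le C$ for all such $u$, so the coefficients of $g$ are bounded by $C$. Thus $g$ converges on $W$, which proves the claim.

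Let $b\mapsto g_b$ be the inverse of evaluation. For $b\neq 0$, the function $g_b$ is invertible, so $|g_b|=|b|$ on $W$. The homomorphism therefore extends to $k_1$ by continuity. The last assertion follows from the Cauchy estimates.
\end{proof}

\begin{lem}\label{lem:exist}
For every countable $k_0\subseteq k$, every nonempty open subset of $\bA^n$ contains a polydisc that is generic over $k_0$.
\end{lem}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. The open set contains a polydisc $U'\times U''$ with $U''\subseteq\bA^1$. Choose a generic polydisc $W'\subseteq U'$, and let $k_1$ and $g_b$ be given by Lemma~\ref{lem:taylor} for $W'$. The field $k_1$ has a countable dense subset, so $k_1\ne k$, and $k_1$ contains no disc of $k$. Choose a classical point $c\in U''$ outside $k_1$, and let $\delta>0$ be its distance to $k_1$. Choose $\theta<1$ with $\theta|c|<\delta$.

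For every $b\in k_1$, we have $|g_b-b|\le\theta|b|<|c-b|$ on $\theta W'$. Indeed, if $|b|\le|c|$ this follows from the choice of $\theta$, and otherwise $|c-b|=|b|$. So if $W''\subseteq U''$ is a disc around $c$ of radius less than $\delta$, then no function $x_n-g_b$ vanishes on $\theta W'\times W''$. Every nonzero $P\in k_0[x]$ is a product of such functions and of some $g_b$ with $b\neq0$. Hence $\theta W'\times W''$ is generic.
\end{proof}

Say that a subset of $\bA^n$ is \textbf{defined over} $k_0$ if the membership of a point $p$ depends only on the numbers $|P(p)|$ with $P\in k_0[x]$. A $\sigma$-compact open set is a countable union of basic open sets, each of which involves finitely many polynomials. So it is defined over some countable subfield. The same then holds for a closed $G_\delta$ subset of $\bA^n$.

\begin{cor}\label{cor:constant}
Let $V$ be a smooth variety over $k$. A continuous real function on a nonempty open subset of $V^\an$ is constant on some nonempty open subset.
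\end{cor}
\begin{proof}
By Fact~\ref{fact:basic}(2), we may assume that the function $f$ is defined on a polydisc. The sets $\{f<r\}$ for $r\in\mathbb Q$ are open and $\sigma$-compact, so they are all defined over one countable subfield $k_0$. Then $f$ is constant on any smaller polydisc that is generic over $k_0$.
\end{proof}

\subsection{A topological minimum principle}\label{sec:min}
\begin{Def}
Let $N$ be a topological space. A continuous function $v:N\to[0,\infty]$ is \textbf{descending} if, for every real $r>0$,
\[
\{v\le r\}\cap\overline{\{v>r\}}\subseteq\overline{\{v<r\}}.
\]
\end{Def}

The pullback of a descending function under a continuous open map is descending. In particular, the notion is invariant under homeomorphisms and under restriction to open subsets.

\begin{lem}\label{lem:desc}
\begin{enumerate}
\item If $f$ is a nonconstant regular function on an irreducible variety over $k$, then $|f|$ and $|f|^{-1}$ are descending.
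\item Let $X$ be an irreducible projective variety over $k$, with homogeneous coordinates $z_i$, and let $s$ be a form of degree $e$. Then $v=|s|/\max_i|z_i|^e$ is descending on $X^\an$.
\end{enumerate}
\end{lem}
\begin{proof}
By Fact~\ref{fact:line}, the functions $|T|$ and $|T|^{-1}$ are descending on $\bA^1$. Since $f$ is flat, hence open, (1) follows.

For (2), let $p\in\{v\le r\}\cap\overline{\{v>r\}}$. Choose $i$ with $|z_i(p)|$ maximal, and put $f=s/z_i^e$. Then $v\le|f|$ near $p$, with equality at $p$. So $p\in\{|f|\le r\}\cap\overline{\{|f|>r\}}$, and in particular $f$ is nonconstant. By (1), $p\in\overline{\{|f|<r\}}\subseteq\overline{\{v<r\}}$.
\end{proof}

\begin{Def}
Let $U\to V$ be a morphism of varieties over $k$. Assume that $V$ is smooth, that the nonempty fibers are affine of pure dimension $1$, and that $U^\an\to V^\an$ is open. The restriction $g:N\to V^\an$ of this map to an open subset $N\subseteq U^\an$ is called a \textbf{curve fibration}. We write $N_t=g^{-1}(t)$.
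\end{Def}

The fiber $N_t$ is open in the analytification of an affine curve over $\cH(t)$. By Fact~\ref{fact:basic}(1), it is locally connected and has no nonempty compact open subset.

\begin{prop}\label{prop:min}
Let $g:N\to V^\an$ be a curve fibration and let $v$ be a descending function on $N$. Let $\Omega$ be a nonempty relatively compact open subset of a fiber $N_t$, with boundary $\partial\Omega$ in $N_t$. Suppose that
\[
\min_{\overline\Omega}v<\min_{\partial\Omega}v.
\]
Then $v$ has a zero in $\Omega$, and $g(v^{-1}(0))$ is a neighborhood of $t$.
\end{prop}
\begin{proof}
Choose $r_0$ strictly between the two minima. The set $A=\Omega\cap\{v\le r_0\}$ is compact, and it is open in $N_t\cap\{v\le r_0\}$. So $A$ has a relatively compact open neighborhood $N'$ in $N$ with
\[
\overline{N'}\cap N_t\cap\{v\le r_0\}=A.
\]
The compact set $g(\partial N'\cap\{v\le r_0\})$ does not contain $t$. Let $W$ be a connected open neighborhood of $t$ disjoint from it. For $s\in W$, put
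\[
\uv(s)=\min\Bigl(r_0,\ \inf_{N'\cap N_s}v\Bigr).
\]
For $r<r_0$, we have $\{\uv\le r\}=W\cap g(\overline{N'}\cap\{v\le r\})$, which is closed in $W$. For $r\le r_0$, we have $\{\uv<r\}=W\cap g(N'\cap\{v<r\})$, which is open. So $\uv$ is continuous, and the infimum is attained whenever $\uv(s)<r_0$.

Suppose that $\uv$ takes a value in $(0,r_0)$. By Corollary~\ref{cor:constant}, it is equal to a constant $r\in(0,r_0)$ on a nonempty open set $W'\subseteq W$. Take $s\in W'$ and a point of $N'\cap N_s$ at which $v=r$. Let $\Lambda$ be the connected component of this point in $N'\cap N_s$. If $v\le r$ on $\Lambda$, then $\overline\Lambda$ misses $\partial N'$, so $\Lambda$ is a compact open subset of $N_s$. This is impossible. Hence $v>r$ somewhere on $\Lambda$. Being connected, $\Lambda$ contains a point of $\{v\le r\}\cap\overline{\{v>r\}}$. The open set $N'\cap g^{-1}(W')$ is a neighborhood of this point, so it meets $\{v<r\}$ because $v$ is descending. This contradicts $\uv=r$ on $W'$.

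Thus $\uv$ takes only the values $0$ and $r_0$. Since $W$ is connected and $\uv(t)<r_0$, we get $\uv=0$ on $W$. Both assertions follow.
\end{proof}

Taking for $\Omega$ a relatively compact neighborhood of the zeros of $v$ in $N_t$, we obtain the following.

\begin{cor}\label{cor:open}
Let $g:N\to V^\an$ be a curve fibration and let $v$ be a descending function on $N$. If $v^{-1}(0)\cap N_t$ is compact and nonempty, then $g(v^{-1}(0))$ is a neighborhood of $t$.
\end{cor}

\section{Proof of the main theorem}\label{sec:proof}
\textbf{In this section, $X$, $Y$, $k$ and $k'$ are as in Theorem~\ref{thm:main}, and $\varphi:X^\an\to Y^\an$ is a homeomorphism.} Put $d=\dim Y$, and fix a finite surjective morphism $\pi:Y\to\mathbb P^d_{k'}$. The map
\[
\Phi=\pi\circ\varphi:X^\an\to\bP^d
\]
is continuous and open, and there is an integer $m$ such that its fibers have at most $m$ points.

Fix a projective embedding of $X$ and a form $s$ of positive degree that does not vanish identically on $X$. Let $D\subseteq X^\an$ be its zero set, and put
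\[
D'=\varphi(D),\qquad E=\Phi(D).
\]
Our goal is to show that $D'$ is Zariski closed. By Lemma~\ref{lem:desc}(2), $D'$ is the zero set of a descending function $v$ on $Y^\an$.

\begin{lem}\label{lem:sheet}
Let $S\subseteq E$ be nonempty. There is an open set $O\subseteq X^\an$ such that $O\cap\Phi^{-1}(S)$ is contained in $D$ and is mapped by $\Phi$ homeomorphically onto a nonempty open subset of $S$.
\end{lem}
\begin{proof}
Choose a point of $S$ whose fiber under $\Phi$ is as large as possible. Choose disjoint open neighborhoods $O_1,\dots,O_l$ of the points of this fiber, and put $S_0=S\cap\bigcap_i\Phi(O_i)$. Each point of $S_0$ has exactly one preimage in each $O_i$, and no other preimage. Since $\Phi$ is open, this gives continuous sections $\sigma_i:S_0\to O_i$. The closed sets $\sigma_i^{-1}(D)$ cover $S_0$. So one of them contains a nonempty set $S\cap U$, where $U\subseteq\bigcap_i\Phi(O_i)$ is open. For this $i$, take $O=O_i\cap\Phi^{-1}(U)$.
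\end{proof}

Since $D$ is nowhere dense, the lemma shows that $E$ is nowhere dense. The set $E$ is locally connected, as a Hausdorff continuous image of a compact locally connected space. It is also a closed $G_\delta$, since it is the intersection of the open sets $\pi(\{v<1/n\})$.

Choose homogeneous coordinates $[x_0:\dots:x_{d-1}:y]$ with $[0:\dots:0:1]\notin E$. We use $x=(x_1,\dots,x_{d-1})$ and $y$ as coordinates on the chart $\bA^d=\{x_0=1\}$. The projection $E\cap\bA^d\to\bA^{d-1}$ is proper. Let $k_0\subseteq k'$ be a countable subfield over which $E\cap\bA^d$ is defined. Let $W\subseteq\bA^{d-1}$ be a polydisc generic over $k_0$, and let $a$, $k_1$ and $g_b$ be as in Lemma~\ref{lem:taylor}. Define a continuous map
\[
q:W\times\bA^1\to\bA^1_{k_1},\qquad
\Bigl|\sum_i b_iy^i\Bigr|(q(p))=\Bigl|\sum_i g_{b_i}y^i\Bigr|(p).
\]
For $P\in k_0[x,y]$, the number $|P(p)|$ is the absolute value of $P(a,y)$ at $q(p)$. Hence, if $E_W=E\cap(W\times\bA^1)$ and $E_1=q(E_W)$, then
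\[
E_W=q^{-1}(E_1).
\]

\begin{prop}\label{prop:finite}
The set $E_1$ is finite, and each of its points is classical or of type 4.
\end{prop}
\begin{proof}
On the line $x=a$, the map $q$ is the projection $\bA^1_{k'}\to\bA^1_{k_1}$, which is onto. So $E_1$ is the image of the compact set $E\cap\{x=a\}$. The connected components of $E_W$ are open in $E_W$, so only finitely many of them meet this compact set. Hence $E_1$ is a finite union of connected sets. By Fact~\ref{fact:line}, it suffices to show that $E_1$ contains no point $\eta=\eta(b,\rho)$.

Suppose that it does. The nowhere dense set $q^{-1}(\eta)\subseteq E$ is the complement, in the connected space $W\times\bA^1$, of the two disjoint nonempty open sets
\[
U^+=q^{-1}\bigl(\bA^1_{k_1}\setminus B(b,\rho)\bigr),\qquad U^-=q^{-1}\bigl(B(b,\rho)\setminus\{\eta\}\bigr).
\]
Their closures in $W\times\bA^1$ cover this space, so $S=\overline{U^+}\cap\overline{U^-}$ is a nonempty subset of $E$. By Lemma~\ref{lem:sheet}, there is a connected open set $O\subseteq\Phi^{-1}(W\times\bA^1)$ with $\emptyset\ne O\cap\Phi^{-1}(S)\subseteq D$.

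As $X$ is normal, $O\setminus D$ is connected and dense in $O$. Its image misses $S$, so it lies in one of the two closures, say $\overline{U^+}$. Then $\Phi(O)\subseteq\overline{U^+}$. But $\Phi(O)$ is open and meets $S$, so it meets $U^-$. This is a contradiction, and the other case is symmetric.
\end{proof}

The next step is the one that uses $\dim X\ge2$. It rests on the fact that many curves pass through a classical point.

\begin{prop}\label{prop:thin}
Every point of $E_1$ is classical. Thus $E_W$ is a finite union of graphs $y=g_b(x)$.
\end{prop}
\begin{proof}
Suppose that $E_1$ contains a point of type 4. Write it as $\bigcap_nB(b_n,\rho_n)$, with $b_n\in k_1$ and with $\rho_n$ strictly decreasing to $\rho>0$. Choose $\theta<1$ with $\theta\rho_1<\rho$. Let $S\subseteq E$ be the preimage of this point under $q$ in $\theta W\times\bA^1$. Since $E_1$ is finite, $S$ is open in $E$.

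\medskip\noindent\emph{Step 1: the shape of $S$.}
Put $z=y-g_{b_1}+b_1$, so that $(x,z)$ are coordinates on $\theta W\times\bA^1$. On $\theta W$, we have $|g_{b_n-b_1}-(b_n-b_1)|\le\theta\rho_1<\rho$. Therefore
\[
S=\Bigl\{z\in\bigcap_nB_n\Bigr\},
\]
where $B_n$ denotes the disc $B(b_n,\rho_n)$ over $k'$. Since $S$ has empty interior, the $B_n$ have no common classical point. So their intersection is a point $\tau$ of type 4 over $k'$, and $S$ is a polydisc over $\cH(\tau)$.

The field $\cH(\tau)$ is complete, with divisible value group and algebraically closed residue field of characteristic $0$. So it is algebraically closed. A nonzero polynomial in $z$ is invertible on $B_n$ for large $n$, so $k'[z]$ is dense in $\cH(\tau)$. For $\delta>0$, let $S_\delta$ be the set of points of $S$ at which
\[
|x_i-f_i(z)|<\delta\qquad(1\le i\le d-1)
\]
for some polynomials $f_i\in k'[z]$. This set is open in $S$. It contains the $\cH(\tau)$-rational points of $S$, so it is dense.

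\medskip\noindent\emph{Step 2: a classical point and $m+1$ discs.}
Let $O\subseteq\Phi^{-1}(\theta W\times\bA^1)$ be given by Lemma~\ref{lem:sheet} for $S$. Then $O\cap\Phi^{-1}(S)$ is open in $D$. The singular locus of $X$ has codimension at least $2$, so it meets $D$ in a nowhere dense subset of $D$. By Remark~\ref{rmk:comeager} and the Baire theorem, there is a classical point $o\in O\cap D$, smooth in $X$, with $\Phi(o)\in S_\delta$ for all $\delta>0$.

Write $\xi_i=x_i\circ\Phi$ and $\zeta=z\circ\Phi$ on $O$. After rescaling the $x_i$, we may assume that $|\xi_i|\le1$. Identify a neighborhood of $o$ in $O$ with a polydisc centered at $o$. Since $\dim X\ge2$, there are $m+1$ distinct lines through $o$ in this polydisc that are not contained in $D$. On these lines, choose closed discs $C_0,\dots,C_m$ around $o$ so small that $C_j\cap D=\{o\}$. Put $C=\bigcup_jC_j$. Since $O\cap\Phi^{-1}(S)\subseteq D$, we have
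\begin{equation}\label{eq:isolated}
C\cap\zeta^{-1}(\tau)=\{o\}.
\end{equation}
Discard finitely many $B_n$ and renumber, so that $\zeta$ maps the boundary point of each $C_j$ in its line outside $B_1$. The set $\zeta(C_j)$ is connected and contains both $\tau$ and a point outside $B_1$. Hence it contains the boundary point of every closed disc $B$ with $\tau\in B\subseteq B_1$.

\medskip\noindent\emph{Step 3: a three circles theorem.}
Fix $i$, an integer $n\ge2$ and a polynomial $h\in k'[z]$, and put $b=b_{n+1}$. For $\rho_{n+1}\le r\le\rho_1$, let $M_h(r)$ be the maximum of $|\xi_i-h(\zeta)|$ on the nonempty compact set $C\cap\{|\zeta-b|=r\}$. We claim that $\log M_h$ is a convex function of $\log r$.

For integers $\alpha\ge1$ and $\beta$, the function $(x_i-h(z))^\alpha(z-b)^\beta$ is regular and nonconstant on $\{z\ne b\}$. Since $\Phi$ is open, Lemma~\ref{lem:desc}(1) shows that
\[
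|\xi_i-h(\zeta)|^{-\alpha}\,|\zeta-b|^{-\beta}
\]
is descending on $O\cap\{\zeta\ne b\}$. It has no zero. The linear projection of our polydisc along the line of $C_j$ is a curve fibration over $k$. For $\rho_{n+1}\le r_1<r_2\le\rho_1$, the set $\Omega=C_j\cap\{r_1<|\zeta-b|<r_2\}$ is open in this line, because it misses the boundary point of $C_j$. Proposition~\ref{prop:min}, applied to $\Omega$ for each $j$, gives
\[
M_h(r)^\alpha r^\beta\le\max\bigl(M_h(r_1)^\alpha r_1^\beta,\ M_h(r_2)^\alpha r_2^\beta\bigr)\qquad(r_1<r<r_2).
\]
As $\beta/\alpha$ is an arbitrary rational number, the claim follows.

\medskip\noindent\emph{Step 4: the discs have the same image.}
Fix $i$ and $\delta\in(0,1)$. Choose $f\in k'[z]$ with $|\xi_i-f(\zeta)|<\delta$ at $o$. By (\ref{eq:isolated}) and compactness, this inequality holds on $C\cap\zeta^{-1}(B_n)$ for some $n\ge2$. Put $b=b_{n+1}$ and write $f=\sum_lc_l(z-b)^l$. Let $h$ be the sum of the terms for which $|c_l|\rho_1^l\le1$. Then $M_h(\rho_1)\le1$.

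We claim that every term of $f-h$ satisfies $|c_l|\rho_{n+1}^l\le\delta$. Otherwise there is a nonempty open interval $I\subseteq(\rho_{n+1},\rho_n)$ and a term of $f-h$, of index $l$, such that for $r\in I$ the number $|c_l|r^l$ exceeds both $\delta$ and the corresponding numbers for the other terms of $f-h$. Then $M_h(r)=|c_l|r^l$ for $r\in I$. By convexity, $M_h(\rho_1)\ge|c_l|\rho_1^l>1$, a contradiction.

It follows that $M_h(\rho_{n+1})\le\delta$. By convexity again,
\[
M_h(\rho_2)\le\delta^\kappa,\qquad\text{where }\kappa=\frac{\log(\rho_1/\rho_2)}{\log(\rho_1/\rho)}>0.
\]
The exponent $\kappa$ does not depend on $\delta$.

Let $\eta$ be the boundary point of $B_2$. We have shown that, on $C\cap\zeta^{-1}(\eta)$, each $\xi_i$ is uniformly approximated, arbitrarily well, by polynomials in $\zeta$. So $\Phi$ maps this set to a single point, namely an $\cH(\eta)$-rational point of the fiber $\{z=\eta\}$. By Step 2, each $C_j$ contains a point of $\zeta^{-1}(\eta)$. These $m+1$ points are distinct, because the $C_j$ meet only at $o$ and $\zeta(o)=\tau$. This contradicts the choice of $m$.
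\end{proof}

\begin{prop}\label{prop:siegel}
The set $E$ is contained in an algebraic hypersurface of $\bP^d$.
\end{prop}
\begin{proof}
After an affine change of the coordinates $x$, we may assume that $W$ is the unit polydisc centered at $0$. Write $|x|=\max_i|x_i|$. Let $P\in k'[x,y]$ have degree at most $n$. For $0<r<1$, let $M(r)$ be the maximum of $|P|$ on $E\cap\{|x|\le r\}$, taken to be $0$ if this set is empty. We claim that
\begin{equation}\label{eq:BW}
|P(p)|\le M(r)\bigl(|x(p)|/r\bigr)^{n+1}\qquad\text{for }p\in E\cap\bA^d\text{ with }|x(p)|\ge r.
\end{equation}

We may assume that $|x(p)|=|x_1(p)|$ and that $P(p)\ne0$. Work in the chart $x_1\ne0$, with coordinates $t=1/x_1$, $u=(x_2/x_1,\dots,x_{d-1}/x_1)$ and $y/x_1$. There, $h=P/x_1^{n+1}$ is a polynomial divisible by $t$. Let $V_0\subseteq\mathbb A^{d-2}$ be the Zariski open set of values of $u$ over which $h$ is not identically zero, or equivalently not constant. Then $u(p)\in V_0^\an$. Over $V_0$, the nonempty fibers of the morphism $(h,u)$ to $\mathbb A^1\times V_0$ are curves, so this morphism between smooth varieties is flat. Composing it with $\pi$, and restricting to the open set $N\subseteq Y^\an$ where $|t|<1/r$, gives a curve fibration $g$.

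Let $K$ be the compact set of points of $E$ in this chart with $u=u(p)$ and $|t|\le1/r$. Let $K'$ be its image under $(h,u)$, a compact subset of the affine line over $\cH(u(p))$. At the points of $K$ with $|t|=1/r$, we have $|x|=r$, and so $|h|\le c$, where $c=M(r)/r^{n+1}$. Hence, over any point of $K'$ with $|h|>c$, the zeros of $v$ in $N$ form a nonempty compact set. By Corollary~\ref{cor:open}, $K'\cap\{|h|>c\}$ is open in the subset $\{|h|>c\}$ of this line. It is also closed and bounded there, while $\{|h|>c\}$ is connected and unbounded. So it is empty. Thus $|h(p)|\le c$, which is (\ref{eq:BW}).

By Proposition~\ref{prop:thin}, $E_W$ is the union of finitely many graphs $y=g_b(x)$. The polynomials of degree at most $n$ form a vector space of dimension $\binom{n+d}{d}$. Requiring each $P(x,g_b(x))$ to vanish to order at least $n+2$ at $0$ imposes $O(n^{d-1})$ linear conditions. So, for large $n$, some $P\neq0$ satisfies them all. For this $P$, we have $M(r)=O(r^{n+2})$ as $r\to0$. Letting $r\to0$ in (\ref{eq:BW}), we see that $P$ vanishes at every point of $E\cap\bA^d$ with $x\neq0$. It also vanishes at those with $x=0$. Hence $E$ lies in the union of $\{P=0\}$ and the hyperplane at infinity.
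\end{proof}

\begin{thm}\label{thm:zariski}
For every Zariski closed $Z\subseteq X$, there is a Zariski closed $Z'\subseteq Y$ with $\varphi(Z^\an)=Z'^{\,\an}$.
\end{thm}
\begin{proof}
Every proper Zariski closed subset of $X$ is a finite intersection of hypersurface sections. So it suffices to show that $D'$ is Zariski closed.

By Proposition~\ref{prop:siegel}, $E$ lies in a hypersurface. Choose new coordinates such that this hypersurface misses $[0:\dots:0:1]$, and let $H\subseteq Y$ be its reduced preimage under $\pi$. Then $D'\subseteq H^\an$, and $H$ is covered by the open sets $\pi^{-1}\{x_i\ne0\}$ for $0\le i\le d-1$. Let $U$ be one of them, and let $g:U\to\mathbb A^{d-1}$ be the composite of $\pi$ with the projection forgetting $y$. It suffices to show that $D'\cap U^\an$ is the analytification of a union of irreducible components of $H\cap U$.

The map $g$ induces a curve fibration, and it is finite on $H\cap U$. So each point of $D'\cap U^\an$ is an isolated zero of $v$ in its fiber. Applying Corollary~\ref{cor:open} to small neighborhoods of such points, we see that $g$ is open on $D'\cap U^\an$. Let $V\subseteq\mathbb A^{d-1}$ be a dense Zariski open set over which $H\cap U$ is finite \'etale, and let $H_V$ be the part of $H\cap U$ above $V$. By openness, $D'\cap H_V^\an$ is dense in $D'\cap U^\an$.

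Now put $U'=U\times_{\mathbb A^{d-1}}H_V$, with projections $p_1$ and $p_2$. The morphism $p_1$ is \'etale, so $U'$ is normal and $v\circ p_1$ is descending. The morphism $p_2$ is the composite of a finite morphism $U'\to\mathbb A^1\times H_V$ and a projection, so it induces a curve fibration. The diagonal is open and closed in $p_1^{-1}(H)=H_V\times_VH_V$. Let $N\subseteq U'^{\,\an}$ be the complement of the off-diagonal part. The zeros of $v\circ p_1$ in $N$ are exactly the diagonal points above $D'\cap H_V^\an$, and there is at most one in each fiber of $p_2$. By Corollary~\ref{cor:open}, $D'\cap H_V^\an$ is open in $H_V^\an$.

It is also closed. So it is the analytification of a union of connected components of the smooth variety $H_V$. Taking closures in $U^\an$ completes the proof.
\end{proof}

To pass from the Zariski topology to the scheme structure, we use the following case of the main theorem of \cite{KLOS}.

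\begin{fact}[\cite{KLOS}]\label{fact:KLOS}
Let $X$ and $Y$ be normal irreducible projective varieties of dimension at least $2$ over uncountable algebraically closed fields of characteristic $0$. Then every homeomorphism between their underlying Zariski spaces is induced by an isomorphism of schemes.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:zariski}, applied to $\varphi$ and $\varphi^{-1}$, we get an inclusion-preserving bijection between the Zariski closed subsets of $X$ and those of $Y$. It gives a homeomorphism of Zariski spaces that agrees with $\varphi$ on closed points. By Fact~\ref{fact:KLOS}, this homeomorphism comes from an isomorphism of schemes $F$. Let $\sigma:k'\to k$ be the induced field isomorphism. For a rational function $f'$ on $Y$ and a classical point $p$ at which $F^*f'$ is defined, we have
\begin{equation}\label{eq:semilinear}
(F^*f')(p)=\sigma\bigl(f'(\varphi(p))\bigr).
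\end{equation}

Choose a smooth classical point $p$ of $X$, and choose $f'$ such that $F^*f'$ belongs to a system of local parameters at $p$. Let $c\in k$ with $|c|<1$. For large $n$, there are classical points $p_n$ with $(F^*f')(p_n)=c^n$ and $p_n\to p$. By (\ref{eq:semilinear}) and the continuity of $\varphi$,
\[
\sigma^{-1}(c)^n=f'(\varphi(p_n))\longrightarrow f'(\varphi(p))=0.
\]
So $|\sigma^{-1}(c)|<1$. Hence the absolute values $|\cdot|$ and $|\sigma^{-1}(\cdot)|$ on $k$ are equivalent, that is, $F$ is continuous. The homeomorphisms $F^\an$ and $\varphi$ agree on the dense set of classical points, so they are equal.

For uniqueness, suppose that $Y=X$ and that $F$ fixes every closed point. Let $f$ be a nonconstant rational function. By (\ref{eq:semilinear}), the image of $(f,F^*f)$ in $k^2$ lies in the graph of $\sigma$, so its Zariski closure is an irreducible curve. This curve contains $(n,n)$ for almost all integers $n$, so it is the diagonal. Thus $F^*f=f$ for every nonconstant $f$, and $F$ is the identity.
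\end{proof}

\subsection{Stable completions}\label{sec:stable}
Suppose that $k$ is algebraically closed and maximally complete, with value group $\mathbb R$. Then the natural map $\widehat X(k)\to X^\an$ is a homeomorphism \cite[Section 14.1]{HL}. Such a field has no countable dense subset, because its value group is uncountable. So Theorem~\ref{thm:main} gives the following.

\begin{cor}
Let $k$ be as above, of residue characteristic $0$. Let $X$ and $Y$ be normal irreducible projective varieties over $k$ of dimension at least $2$. Then every homeomorphism $\widehat X(k)\to\widehat Y(k)$, definable or not, is induced by an automorphism of the valued field $k$ followed by an isomorphism of varieties.
\end{cor}

\section{Examples}\label{sec:examples}
We end with two consequences of Theorem~\ref{thm:main}, and with examples showing that its geometric hypotheses are needed. The field $k$ is admissible throughout.

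\begin{eg}
For $d\ge2$, the group of homeomorphisms of $\bP^d_k$ is
\[
\mathrm{PGL}_{d+1}(k)\rtimes\mathrm{Aut}_{\mathrm{cont}}(k),
\]
where $\mathrm{Aut}_{\mathrm{cont}}(k)$ is the group of continuous automorphisms of $k$. If $k'$ is another admissible field, then $\bP^2_k$ and $\bP^2_{k'}$ are homeomorphic if and only if $k$ and $k'$ are isomorphic as valued fields, up to rescaling the absolute value.
\end{eg}

\begin{eg}\label{ex:hardt}
For $\lambda\in k\setminus\{0,1\}$, let $\mathcal E_\lambda$ be the elliptic curve $y^2=x(x-1)(x-\lambda)$, and put $X_\lambda=\mathcal E_\lambda\times\mathbb P^1$. If $\lambda$ is rational, then $X_\lambda$ has good reduction, so $X_\lambda^\an$ is contractible \cite{Ber99}.

Suppose that $\lambda$ and $\lambda'$ are rational and that $X_\lambda^\an$ and $X_{\lambda'}^\an$ are homeomorphic. Passing to Albanese varieties, we see that $\mathcal E_{\lambda'}$ is isomorphic to a conjugate of $\mathcal E_\lambda$ under an automorphism of $k$. Their $j$-invariants are rational, hence equal. So this single smooth projective family contains infinitely many pairwise non-homeomorphic contractible spaces.
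\end{eg}

\begin{eg}
The theorem fails for $\bP^1$. Exchange the discs $\{|T|<1\}$ and $\{|T-1|<1\}$ by translations, and fix all other points. This is a homeomorphism that fixes the integers $n\ge2$ and moves $0$. No automorphism of the scheme $\mathbb P^1_k$ does so.

It also fails without normality, since the normalization of the product of a cuspidal cubic with $\mathbb P^1$ induces a homeomorphism of analytifications. Finally, it fails for $\bA^2$, which has the homeomorphisms $(x,y)\mapsto(x,y+f(x))$ with $f$ a transcendental entire function.
\end{eg}

Our proof uses both assumptions on the field. Lemma~\ref{lem:exist} fails when $k$ has a countable dense subfield, and Fact~\ref{fact:split} fails in positive residue characteristic. We do not know whether the theorem itself needs them.

\begin{question}\label{question}
Does Theorem~\ref{thm:main} hold over $\mathbb C_p$, or over a maximally complete extension of it? In particular, does the topological space $\bP^2_{\mathbb C_p}$ determine the prime $p$?
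\end{question}

\begin{thebibliography}{KLOS23}
\bibitem[And63]{And} A. Andreotti, \emph{Th\'eor\`emes de d\'ependance alg\'ebrique sur les espaces complexes pseudo-concaves}, Bull. Soc. Math. France 91 (1963).
\bibitem[Ber90]{Ber90} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.
\bibitem[Ber93]{Ber93} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem[Ber99]{Ber99} V. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. 137 (1999).
\bibitem[dF19]{dF} A. B. de Felipe, \emph{Topology of spaces of valuations and geometry of singularities}, Trans. Amer. Math. Soc. 371 (2019).
\bibitem[Duc18]{Duc} A. Ducros, \emph{Families of Berkovich spaces}, Ast\'erisque 400 (2018).
\bibitem[Har80]{Hardt} R. Hardt, \emph{Semi-algebraic local-triviality in semi-algebraic mappings}, Amer. J. Math. 102 (1980).
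\bibitem[HL16]{HL} E. Hrushovski and F. Loeser, \emph{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Stud. 192, Princeton Univ. Press, 2016.
\bibitem[HLP14]{HLP} E. Hrushovski, F. Loeser and B. Poonen, \emph{Berkovich spaces embed in Euclidean spaces}, Enseign. Math. 60 (2014).
\bibitem[KL97]{KL} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).
\bibitem[KLOS23]{KLOS} J. Koll\'ar, M. Lieblich, M. Olsson and W. Sawin, \emph{What determines an algebraic variety?}, Ann. of Math. Stud. 216, Princeton Univ. Press, 2023.
\bibitem[PS17]{PS} Y. Peterzil and S. Starchenko, \emph{Topological groups, $\mu$-types and their stabilizers}, J. Eur. Math. Soc. 19 (2017).
\bibitem[Poi13]{Poi} J. Poineau, \emph{Les espaces de Berkovich sont ang\'eliques}, Bull. Soc. Math. France 141 (2013).
\bibitem[Ye19]{Ye} J. Ye, \emph{A note on $\mu$-stabilizers in ACVF}, arXiv preprint, 2019.
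\end{thebibliography}
\end{document}
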